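\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\Om{\Omega}

\begin{document}
\title[Nodal surfaces in convex domains]{On the topology of the nodal surface of the second eigenfunction in convex domains of $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given integers $g\ge0$ and $b\ge1$, we construct a smooth bounded convex domain $\Om\subset\R^3$ such that the second eigenvalue of
\[\begin{cases}
-\Delta u=\lambda u&\text{ in }\Om\\
u=0&\text{ on }\partial\Om
\end{cases}\]
is simple, and the nodal set of its eigenfunction is a smooth surface of genus $g$ which meets $\partial\Om$ along exactly $b$ closed curves. This disproves a 1994 conjecture of Liboff, according to which there is always a single curve. In every dimension $n\ge3$ we obtain convex domains where the trace of the nodal set on the boundary has arbitrarily many components.
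\end{abstract}
\maketitle

\section{Introduction}
A long-standing problem in spectral geometry is to describe the zeros of a nontrivial solution of
\begin{equation}\label{i0}
\begin{cases}
-\Delta u=\lambda_2u&\text{ in }\Om\\
u=0&\text{ on }\partial\Om,
\end{cases}
\end{equation}
where $\Om\subset\R^n$ is a bounded domain and $\lambda_2$ is its second Dirichlet eigenvalue. By Courant's theorem the nodal set
\[N=\overline{\{p\in\Om:\ u(p)=0\}}\]
divides $\Om$ into two pieces, but this says little about $N$ itself. From a large literature we select the results which bear on convex domains.

Payne \cite{p1} conjectured that in the plane $N$ cannot be a closed curve. For convex domains with some symmetry this was shown by Payne \cite{p2} and Lin \cite{lin}. The general planar convex case is completely understood.

\begin{theorem*}[\bf Melas \cite{m}, Alessandrini \cite{a}]
If $\Om\subset\R^2$ is bounded and convex, then $N$ is a simple arc which meets $\partial\Om$ at exactly two points.
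\end{theorem*}

Some hypothesis on $\Om$ is needed. Nodal sets which do not reach the boundary were found in \cite{hhn} for $n=2$ and in \cite{f,k} for $n\ge3$. If one is free to choose a Riemannian metric, the nodal set can even be prescribed, see Enciso and Peralta-Salas \cite{ep2}.

Yau \cite[Problem 45]{y} asked what remains of the theorem of Melas in higher dimensions. Jerison \cite{j} treated long and thin convex domains, and a recent preprint contains the following result.

\begin{theorem*}[\bf Sun \cite{s}]
If $\Om\subset\R^n$ is bounded and convex, then $N\cap\partial\Om\ne\emptyset$.
\end{theorem*}

The planar theorem gives more than this, because it determines the topology of $N$ and of $N\cap\partial\Om$. Two questions are therefore left in dimension three.
\medskip

\noindent{\bf Question 1}: {\em If $\Om\subset\R^3$ is convex, is $N\cap\partial\Om$ a single simple closed curve?}
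\medskip

\noindent{\bf Question 2}: {\em If $\Om\subset\R^3$ is convex, must $N$ be a disk? If not, which surfaces occur?}
\medskip

Liboff \cite{l} conjectured that the answer to Question 1 is yes, and checked this on a number of explicit domains. We show that the conjecture is false, and we answer Question 2 by realizing every compact connected orientable surface with boundary. All our examples are close to the prism given, in cylindrical coordinates, by
\[\Pi=\{0<r<4,\ |\theta|<\pi/5,\ 0<z<\pi\},\]
whose nodal set is a flat rectangle.

\begin{theorem}\label{t1}
For any integers $g\ge0$ and $b\ge1$ there is a bounded convex domain $\Om\subset\R^3$, as close as we wish to $\Pi$ in the Hausdorff distance, with the following properties.
\begin{itemize}
\item $\partial\Om$ is smooth with positive principal curvatures, and $\lambda_2$ is simple.\hfill$(P0)$
\item $N$ is a smooth connected orientable surface of genus $g$, transversal to $\partial\Om$.\hfill$(P1)$
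\item $N\cap\partial\Om$ consists of exactly $b$ disjoint simple closed curves.\hfill$(P2)$
\item $u$ has at least $b+1$ critical points in $\Om$.\hfill$(P3)$
\end{itemize}
\end{theorem}

The list of surfaces in Theorem \ref{t1} is complete. Indeed a nonsingular nodal surface is two-sided, hence orientable. It is connected, because each component separates $\Om$ and there are only two nodal domains. Its boundary is not empty by Sun's theorem, which we use only for this remark. We know of no earlier convex example in which $N$ is not a disk. Property $(P3)$ should be compared with the result of De Regibus and Grossi \cite{dg} that $u$ has exactly two critical points in planar convex domains of large eccentricity.

Let us outline the construction. The main idea comes from the work of Gladiali and Grossi \cite{gg} on the torsion problem. They start from the solution $\frac12(1-y^2)$ in a strip, which is degenerate along a whole line. They add a small harmonic function whose trace on that line is a polynomial with prescribed zeros, and the trace then dictates the topology of a level set. Their domains are not convex.

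Here the degenerate line is the edge $r=0$ of $\Pi$. If $\phi$ denotes the first eigenfunction, then $u/\phi$ behaves like $r^{5/2}\sin\frac{5\theta}2$ near this edge. We add a small solution whose trace $F(z)$ on the edge is close to a multiple of
\[\prod_{i=1}^m(\cos z-\cos z_i)^2 .\]
Near $z=z_i$ the sign of the new eigenfunction is, to leading order, that of
\[F(z)-\frac{F''(z)}{14}\,r^2+c\,r^{5/2}\sin\frac{5\theta}2,\qquad c>0.\]
The second term is forced by the equation. Since $\frac52>2$, it prevails over the third for small $r$. So if $F(z_i)$ is positive and very small, a negative island appears on the positive face of the prism.

In contrast with \cite{gg} we do not define the domain as a level set. We produce $F$ by deforming a distant, positively curved part of the boundary, which preserves convexity. This step uses the duality proof of Runge's theorem due to Lax \cite{lax}; see \cite{ep1} for the use of such approximation theorems to prescribe level sets.

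The islands give only surfaces of genus zero. To create handles we round off the edge and then fold the boundary very slightly across it. The fold produces one more change of sign in the normal direction, and hence a tube which joins two sheets of $N$.

The first part of the construction works in any dimension.

\begin{theorem}\label{t2}
For any $n\ge3$ and $m\ge1$ there is a bounded convex domain $\Om\subset\R^n$ satisfying $(P0)$ such that $N\cap\partial\Om$ has at least $m$ connected components.
\end{theorem}

\section{The edge function $F(z)$}
We call a domain \emph{admissible} if it is bounded and convex and $\lambda_2$ is simple. We normalize $u$ and $\phi>0$ in $L^2$ and set $f=u/\phi$. Along continuous families of domains the sign of $u$ is chosen continuously.

We shall use the boundary Harnack principle \cite{jk}. Let $U_1>0$ and $U_2$ be harmonic in a Lipschitz domain near a boundary point, and suppose that both vanish on the boundary there. Then, in a smaller neighborhood, $U_2/U_1$ is H\"older continuous up to the boundary, and it is bounded away from zero if $U_2>0$. The H\"older estimate depends only on the Lipschitz character, the neighborhoods, $\sup|U_2|$ and the value of $U_1$ at an interior point. This applies also to solutions of $\Delta U+\lambda U=0$, even with different values of $\lambda\ge0$, since $e^{\sqrt\lambda t}U$ is harmonic in one more variable.

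In particular $f\in C(\overline\Om)$, and from now on we set
\[N=\{p\in\overline\Om:\ f(p)=0\}.\]
For smooth domains this agrees with the earlier definition, by Hopf's lemma. Eigenvalues and simple eigenfunctions are continuous under Hausdorff convergence of convex domains \cite[Chapter 2]{h}. Together with the uniform H\"older estimate this gives two facts.
\begin{itemize}
\item[(H1)] If convex domains $\Om_j$ converge to an admissible $\Om$, then they are eventually admissible and $f_j\to f$ uniformly. By this we mean that $f_j(p_j)\to f(p)$ whenever $\overline\Om_j\ni p_j\to p$.
\item[(H2)] If near some point all these domains are invariant under translations in a direction $e$, then $\partial_e^lf_j\to\partial_e^lf$ uniformly near that point, for every $l$, with uniform H\"older bounds.
\end{itemize}
For (H2), note that $\partial_e^lu_j$ and $\partial_e^l\phi_j$ are again locally bounded solutions which vanish on the boundary. In (H2) we may replace the denominators $\phi_j$ by positive harmonic functions which vanish on the boundary and have a positive limit.

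We next describe solutions near an edge. Write $x+iy=re^{i\theta}$ and
\[W_\nu=\Big\{|\theta|<\frac\pi{2\nu}\Big\},\qquad Y=r^\nu\cos\nu\theta,\qquad X=r^\nu\sin\nu\theta,\qquad T=\partial_z^2+\lambda .\]
The symbol $O_*(r^\gamma)$ denotes a function which remains $O(r^\gamma)$ after any number of applications of $r\partial_r$, $\partial_\theta$ and $\partial_z$. Expansions of the following kind are classical \cite{ko}. We include a proof because we need uniformity as $\nu\to1$.

\begin{lemma}\label{l:edge}
Let $1\le\nu\le3$, $a>0$, and let $I'\Subset I$ be intervals. Let $u\in H^1$ solve $\Delta u+\lambda u=0$ in $(W_\nu\cap\{r<2a\})\times I$ and vanish on the two faces of the wedge. Then there are smooth functions $A_k(z)$ such that, for $r\le a$ and $z\in I'$,
\begin{equation}\label{exp}
\frac uY=A_1+A_2X+A_3(3X^2-Y^2)-\frac{TA_1}{4(\nu+1)}\,r^2+O_*\big(r^{\min\{\nu+2,4\}}\big).
\end{equation}
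Each derivative of $A_k$ and each constant in the remainder is bounded by $C\|u\|_{L^2}$, with $C$ independent of $\nu$ and locally uniform in $\lambda\in\mathbb C$. If $\nu$, $\lambda$ and $u$ converge in $\R$, $\mathbb C$ and $L^2$, then the $A_k$ converge with all their derivatives.
\end{lemma}

\begin{proof}
Let $\|u\|_{L^2}=1$. All the derivatives $\partial_z^lu$ are solutions, so they are bounded for $r\le3a/2$ and $z$ near $I'$. Write
\[u=\sum_{k\ge1}u_k(r,z)e_k(\theta),\qquad e_k=\sin k\big(\tfrac\pi2-\nu\theta\big).\]
For $k=1,2,3$ the functions $r^{k\nu}e_k$ are $Y$, $2XY$ and $(3X^2-Y^2)Y$.

Fix $k\le4$ and $z$, and let $U=\sum_{j\ge k}u_je_j$. The norms $n_l(r)=\|\partial_z^lU(r,\cdot,z)\|_{L^2(d\theta)}$ are bounded and satisfy weakly
\[n_l''+\frac{n_l'}r-\frac{k^2\nu^2}{r^2}\,n_l\ge-n_{l+2}-|\lambda|n_l .\]
If $n_l=O(r^\gamma)$ for all $l$, comparison with a multiple of $r^{\gamma'}$ improves the exponent to $\gamma'=\min\{\gamma+2,k\nu-\frac12\}$. After finitely many steps we reach $k\nu-\frac12$. The barrier $r^{k\nu}(2a-r)$ then gives $n_l=O(r^{k\nu})$.

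So for $k\le3$ the function $a_k=r^{-k\nu}u_k$ is bounded with all its $z$-derivatives. It solves $(r^{2k\nu+1}a_k')'=-r^{2k\nu+1}Ta_k$, and integration gives
\[a_k(r,z)=a_k(0,z)-\frac{Ta_k(0,z)}{4(k\nu+1)}\,r^2+O(r^4).\]
Set $A_1=a_1(0,\cdot)$, $A_2=2a_2(0,\cdot)$ and $A_3=a_3(0,\cdot)$. As the estimates are uniform, the last assertion of the lemma follows.

Let $R$ be the remainder in \eqref{exp} and $\gamma=\min\{\nu+2,4\}$. We have shown that $\partial_z^l(YR)=O(r^{\nu+\gamma})$ in $L^2(d\theta)$ for all $l$. Moreover $YR$ vanishes on the faces, and
\[(\Delta+\lambda)(YR)=-Y\Big(X\,TA_2+(3X^2-Y^2)\,TA_3-\frac{T^2A_1}{4(\nu+1)}r^2\Big)=O_*(r^{\nu+\gamma-2}).\]
Elliptic estimates on balls of radius comparable to $r$ give $YR=O_*(r^{\nu+\gamma})$, and hence $R=O_*(r^\gamma)$.
\end{proof}

From now on $\nu=\frac52$. The eigenvalues of $\Pi$ are $j_{k\nu,l}^2/16+p^2$ with $k,l,p\ge1$, where $j_{s,l}$ is the $l$-th positive zero of the Bessel function $J_s$. Since
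\[j_{5/2,1}=5.76\ldots,\qquad j_{5,1}=8.77\ldots,\qquad j_{5/2,2}=9.09\ldots,\]
the second eigenvalue is simple and corresponds to $(k,l,p)=(2,1,1)$.

Let $K$ be a smooth convex solid of revolution about the $z$-axis, close to $\{r<4,\ 0<z<\pi\}$ and equal to this cylinder for $r<3$. We set
\[\Om_0=K\cap(W_\nu\times\R).\]
By (H1) and separation of variables, $\Om_0$ is admissible and its eigenfunctions are
\begin{equation}\label{base}
\phi=U_1(r,z)\cos\nu\theta,\qquad u=U_2(r,z)\sin2\nu\theta,\qquad U_1,U_2>0.
\end{equation}
Choose a small meridian arc $\Gamma'$ of $\partial K$ along which the curvatures are positive. Let $\Gamma=\Gamma'\times(\theta_1,\theta_2)$, where $0<\theta_1<\theta_2<\pi/5$. We consider smooth vector fields $V$ supported near $\Gamma$, whose support meets $\partial\Om_0$ only inside $\Gamma$. If $V$ is small in $C^2$, then $(\mathrm{id}+V)\Om_0$ is admissible.

For $r<2$ we extend the second eigenfunction of this domain by odd reflection across $z=0$ and $z=\pi$. Every term of \eqref{exp} can then be divided by $\sin z$, and we get
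\begin{equation}\label{w}
\boxed{\,w:=\frac u{Y\sin z}=F(z)+H(z)r^2+B(z)r^\nu\sin\nu\theta+O_*(r^4)\,}
\end{equation}
uniformly for $z\in[0,\pi]$. The coefficients are smooth, and
\begin{equation}\label{H}
H=-\tfrac1{14}\big(F''+2F'\cot z+(\lambda_2-1)F\big).
\end{equation}
The quotient $w/f$ is positive and continuous, and it is smooth away from the axis. For $V=0$ we have $F=H=0$. In this case we also have $B>0$ on $[0,\pi]$, by the boundary Harnack principle in the half wedge $0<\theta<\pi/5$.

\begin{lemma}\label{l:F}
Let $0<z_1<\dots<z_m<\pi$. There is a smooth function $P$ on $[0,\pi]$, positive except at the points $z_i$, with $P(z_i)=P'(z_i)=0<P''(z_i)$, for which the following holds. For $(\e,\mu)$ near the origin of $\R\times\R^m$ there are domains $\Om_{\e,\mu}=(\mathrm{id}+V_{\e,\mu})\Om_0$, depending smoothly on the parameters and with $V_{0,0}=0$, such that
\[F(z_i)=\mu_i,\qquad F'(z_i)=0,\qquad F=\e P+O(\e^2+|\mu|)\ \text{ in every }C^l[0,\pi].\]
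\end{lemma}

\begin{proof}
On a finite-dimensional space of fields $V$, the simple eigenvalue and its eigenfunction, pulled back to $\Om_0$, extend holomorphically to small complex values of the parameters \cite[Chapter VII]{ka}. The uniform estimates of Lemma \ref{l:edge} show that the same is true of $F$. Let $\dot F[V]$ be its derivative at $0$ in the direction $V$.

By Hadamard's formula, the derivative $\dot u$ solves $(\Delta+\lambda_2)\dot u=-\dot\lambda_2u$ in $\Om_0$, with boundary values $-(V\cdot\mathbf n)\partial_{\mathbf n}u$. Only its Fourier component along $\cos\nu\theta$ contributes to $\dot F[V]$. By \eqref{base} this component is the solution $U_\varphi$ of
\[(\Delta+\lambda_2)U_\varphi=0\ \text{ in }\Om_0,\qquad U_\varphi=\varphi\cos\nu\theta\ \text{ on }\partial\Om_0,\]
which is unique among functions with this angular dependence. Since $\partial_{\mathbf n}u\ne0$ on $\Gamma$, every $\varphi\in C_c^\infty(\Gamma')$ is obtained from some $V$.

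For $j\ge1$ let $U^j=c_j(r)\,Y\sin jz$ be the separated solution of the same equation, with $c_j$ smooth and $c_j(0)=1$. We claim that $U^j$ is a limit of functions $U_\varphi$ in $L^2(\Om_0\cap\{r<1\})$.

Let $\eta=\eta_1(r,z)\cos\nu\theta$ be an $L^2$ function, zero for $r>1$ and orthogonal to all the $U_\varphi$. Solve $(\Delta+\lambda_2)\psi=\eta$ with $\psi\in H^1_0(\Om_0)$ of the same angular form. Green's formula gives $\partial_{\mathbf n}\psi=0$ on $\Gamma$. By unique continuation $\psi=0$ for $r>1$. Since $U^j$ vanishes on $\partial\Om_0\cap\{r<3\}$, a second use of Green's formula gives $\int\eta U^j=0$. This proves the claim.

By Lemma \ref{l:edge}, the closure of the range of $\dot F$ in $C^2[0,\pi]$ contains all the functions $\sin jz/\sin z$. It therefore contains all polynomials in $\cos z$. In particular the linear map
\[V\longmapsto\big(\dot F[V](z_i),\dot F[V]'(z_i)\big)_{i\le m}\in\R^{2m}\]
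is onto. Choose $V_1,\dots,V_{2m}$ whose images form a basis.

Approximate $\prod_i(\cos z-\cos z_i)^2$ in $C^2$ by an element of the range, and correct the values and first derivatives at the $z_i$ with these fields. We obtain $V_0$ such that $P=\dot F[V_0]$ has the stated properties. Finally let $V=\e V_0+\sum t_jV_j$. The implicit function theorem solves $F(z_i)=\mu_i$, $F'(z_i)=0$ with $t=O(\e^2+|\mu|)$.
\end{proof}

\section{Proof of Theorem \ref{t1}}
Our intermediate domains have edges, so we first record how nodal sets behave under perturbations of such domains. We say that $p\in N$ is \emph{regular} in each of the following cases:
\begin{itemize}
\item $p\in\Om$ and $\nabla f(p)\ne0$;
\item $\partial\Om$ is smooth near $p\in\partial\Om$, and the tangential gradient of $f$ at $p$ is not zero;
\item near $p\in\partial\Om$ the domain is invariant in a direction $e$, and $\partial_ef(p)\neq0$.
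\end{itemize}

\begin{lemma}\label{l:stab}
Let $\Om_j\to\Om$ be admissible domains. Let $Z$ be a finite, possibly empty, union of disjoint closed solid cylinders, and put $N'=N\setminus\operatorname{int}Z$, $N_j'=N_j\setminus\operatorname{int}Z$. Assume that:
\begin{itemize}
\item[i)] all points of $N'$ are regular;
\item[ii)] near each point of $N'\cap\partial\Om$, with finitely many exceptions outside $Z$, the boundaries converge in $C^\infty$;
\item[iii)] near each exceptional point $p$ all the domains are invariant in one direction $e$, and $\partial_ef(p)\ne0$;
\item[iv)] $N$ misses the bases of the cylinders, and $N$ and $N\cap\partial\Om$ are transversal to their sides.
\end{itemize}
Then for large $j$ all points of $N'_j$ are regular, and there is a homeomorphism $N'\to N_j'$. It preserves the part on the boundary of the domain and the part on $\partial Z$, and on the latter it is close to the identity. The same holds if the cylinders undergo rigid motions which tend to the identity.
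\end{lemma}

\begin{proof}
By (H1), $N_j$ lies in any given neighborhood of $N$ for large $j$. By (H2) we can surround each exceptional point with a thin cylinder, parallel to $e$, in which $\partial_ef_j\ne0$ and on whose bases $f_j$ has opposite signs. In this cylinder $N_j$ and $N$ are graphs over convex cross-sections. So they are closed disks, bounded by one arc on the side of the cylinder and one arc on the boundary of the domain.

Near the rest of $N'$ we identify the domains by diffeomorphisms which tend to the identity in $C^\infty$. Schauder estimates and Hopf's lemma give $f_j\to f$ in $C^1$ up to the boundary. By transversality the zero sets are isotopic there, as surfaces with corners. It only remains to extend the resulting map across the disks.
\end{proof}

Let $m=g+b-1$. The last $b-1$ points $z_i$ will produce boundary curves, and the first $g$ will produce handles.

\begin{theorem}\label{t:holes}
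There are arbitrarily small $\e>0$ and $\mu_{g+1},\dots,\mu_m>0$ such that, with $\mu_1=\dots=\mu_g=0$, the domain $\Om_{\e,\mu}$ has the following properties.
\begin{itemize}
\item[i)] $N$ meets the axis exactly at $z=z_1,\dots,z_g$. All its other points are regular. Only two of them are nonsmooth boundary points, and these lie on the horizontal edges of the face $\theta=-\pi/5$.
\item[ii)] $N$ is obtained from a compact connected surface $\widehat N$, of genus zero and with $b$ boundary curves, by identifying $g$ pairs of boundary points.
\item[iii)] For $i\le g$, the function $f$ has exactly one zero with $z=z_i$, $r>0$ and $\theta=\pm\pi/5$. At this zero $\partial_rf\ne0$.
\item[iv)] $u$ has at least $b-1$ nondegenerate saddle points.
\end{itemize}
\end{theorem}

\begin{proof}
We fix a small $r_1>0$, then take $\e$ small and $0\le\mu_i\le\e^2$. By Lemma \ref{l:F}, $F\ge0$, and $F$ vanishes only at those $z_i$ for which $\mu_i=0$. By \eqref{H}, $H\le-c\e$ on small fixed intervals $I_i$ centered at the $z_i$. We write $w^\pm(r,z)$ and $f^\pm(r,z)$ for the values on the faces $\theta=\pm\pi/5$.
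\medskip

\noindent{\bf Step 1: $N$ is a graph over a planar set.}
By reflection, $\partial_\theta w=0$ on the faces. So \eqref{w} gives
\[\partial_\theta w=\big(\nu Br^\nu+O(r^4)\big)\cos\nu\theta>0\qquad\text{for }0<r\le r_1,\ |\theta|<\pi/5.\]
In $\Om_0$ we have $f=2(U_2/U_1)\sin\nu\theta$. Hence for $r\ge r_1$ and small $\e$, the set $N$ is a regular graph close to $\theta=0$, and $f^-<0<f^+$. It follows that the coordinates $(r,z)$ map $N$ homeomorphically onto the subset
\[Q=\{f^-\le0\le f^+\}\]
of the closed meridian section of $K$.
\medskip

\noindent{\bf Step 2: the face $\theta=-\pi/5$.}
For $0<r\le r_1$ the function
\[r^{-2}w^-=Fr^{-2}+H-Br^{1/2}+O_*(r^2)\]
has negative $r$-derivative. So it has exactly one zero $r=R(z)$ if $F(z)>0$. If $F(z)=0$ it is negative, and we put $R(z)=0$. The function $R$ is continuous, and $\{f^-\le0\}=\{r\ge R(z)\}$ is a closed topological disk.
\medskip

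\noindent{\bf Step 3: the face $\theta=\pi/5$.}
Write
\[w^+=\beta\,(\e q+r^\nu),\qquad\beta=B+O_*(r^{3/2})>0,\qquad q=\frac{F+Hr^2}{\e\beta}.\]
If the intervals $I_i$, and then $r_1$ and $\e$, are small enough, we have $q>0$ for $z\notin\bigcup\operatorname{int}I_i$ and $q_{zz}\ge c>0$ for $z\in I_i$.

Suppose that $\mu_i=0$. Then $q_z(r,z_i)=O(r^2)$. So $q(r,\cdot)$ attains its minimum $q_i(r)$ over $I_i$ at a point $z_i+O(r^2)$, where $F=O(\e r^4)$. With $c_i=-H(z_i)/(\e B(z_i))$, which is bounded away from zero, we find
\[q_i(r)=-\big(c_i+O(r^{3/2})\big)r^2,\qquad rq_i'(r)=-\big(2c_i+O(r^{3/2})\big)r^2.\]
Since $\nu>2$, the function $r^{-\nu}q_i$ has positive derivative and tends to $-\infty$ as $r\to0$. For small $\e$ it crosses the value $-1/\e$ exactly once in $(0,r_1)$.

Together with the convexity in $z$, this shows that
\[\Lambda_i=\{w^+\le0,\ z\in I_i\}\]
is a closed topological disk. It touches the axis only at $(0,z_i)$, and $\nabla w^+\ne0$ on the rest of its boundary. Moreover $r^{-2}w^+(r,z_i)$ has positive derivative and changes sign, which together with Step 2 proves iii).
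\medskip

\noindent{\bf Step 4: conclusion.}
Fix $\e$, and let $\mu_i=0$ for $i\le g$ and $\mu_i=t>0$ for $i>g$. There is $r'>0$, independent of small $t$, such that $\partial_rw^+<0$ on $(0,r']\times I_i$. For $r\ge r'$ the curve $\partial\Lambda_i$ is stable as $t\to0$.

Let $i>g$. On $[0,r']$ the function $\min_{I_i}w^+(r,\cdot)$ decreases strictly from $t$ to a negative value, and the sections of $\Lambda_i$ at fixed $r$ are still intervals. So $\Lambda_i$ is now a smooth disk, disjoint from the axis, with $\nabla w^+\ne0$ on its boundary.

Since $w^-<w^+$ for $r>0$, the set $Q$ is the disk $\{r\ge R(z)\}$ with the interiors of the $m$ disjoint disks $\Lambda_i$ removed. The last $b-1$ of them lie in its interior. Each of the first $g$ touches its boundary at the single point $(0,z_i)$. When we separate the two corners of $Q$ which meet at such a point, $\partial\Lambda_i$ becomes part of the outer boundary curve. This proves ii). Assertion i) is contained in the previous steps.

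Finally let $i>g$ and $t\to0$. By \eqref{w} and \eqref{H},
\[\frac{u(\sqrt t\,x,\sqrt t\,y,z_i+\sqrt t\,z)}{t^{1+\nu/2}\sin z_i}\longrightarrow r^\nu\cos\nu\theta\,\Big(1+cz^2-\frac c7r^2\Big)\]
in $C^2_{loc}(W_\nu\times\R)$, for some $c>0$. The limit has a critical point on $\{\theta=0,\ z=0\}$. Its Hessian there is diagonal, negative in $r$ and $\theta$ and positive in $z$. This proves iv).
\end{proof}

If $g=0$, only the smoothing at the end of this section is left. So let $g\ge1$. We fix $\e,\mu_{g+1},\dots,\mu_m$ as above and write $\Om_\mu$ for the remaining family, with $\mu\in\R^g$ near $0$.

We want to move the singular points of $N$ from the edge to a flat piece of the boundary. The next lemma gives the right way of rounding the edge. We regard a function of $\zeta=Y+iX$, $Y\ge0$, also as a function of $\xi=(X,\xi')\in\R\times\R^3$, where $Y=|\xi'|$. The reason is the identity
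\begin{equation}\label{R4}
\Delta_\zeta(Yv)=Y\Delta_\xi v .
\end{equation}

\begin{lemma}\label{l:D}
There is a domain $D=\{x>h(y)\}\subset W_\nu$, with $h$ smooth, even, convex and constant near $0$, which coincides with $W_\nu$ outside a bounded set and has the following properties.
\begin{itemize}
\item[i)] There is a conformal map $\Psi$ of $\{Y>0\}$ onto $D$, smooth up to the boundary, with $\Psi(0)=h(0)$, $\Psi(\zeta)\sim\zeta^{1/\nu}$ at infinity, and $S:=|\Psi'|^2\asymp(1+|\zeta|)^{2/\nu-2}$.
\item[ii)] There is $G\in C^2(\R^4)$ with $\Delta G=2S$ and $G\asymp|\xi|^2(1+|\xi|)^{2/\nu-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\kappa\in C_c^\infty(-1,1)$ be even and nonnegative, with $\int\kappa=1-1/\nu$. Define $\Psi$ by the Schwarz--Christoffel formula
\[\Psi'(\zeta)=\frac1\nu\exp\Big(-\int\log(\zeta-it)\,\kappa(t)\,dt\Big).\]
Since $\operatorname{Re}\Psi'>0$, the map is injective. Along the boundary the tangent turns monotonically at the rate $\pi\kappa$. After a translation we obtain a convex domain $D$ which satisfies i), and $h$ is constant near $0$ if $\kappa$ vanishes near $0$.

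Put
\[G(\xi)=-\frac1{2\pi^2}\int_{\R^4}\Big(\frac1{|\xi-\eta|^2}-\frac1{|\eta|^2}\Big)S(\eta)\,d\eta .\]
The integral converges because $\nu>2$. The function $G$ is even in each coordinate, $G(0)=0$ and $\Delta G=2S$. By scaling,
\begin{equation}\label{Ginf}
|\xi|^{-2/\nu}G(\xi)\to\frac1{2\nu+2}\qquad\text{as }|\xi|\to\infty,
\end{equation}
uniformly when $\kappa$ stays bounded in $L^\infty$.

Take first $\kappa$ nonincreasing on $[0,1)$. We have
\[\log S=-2\log\nu-\int\log\big(Y^2+(X-t)^2\big)\kappa(t)\,dt,\]
so $S$ is decreasing in each $|\xi_j|$. Let $\eta^*$ be the reflection of $\eta$ in $\{\eta_j=0\}$. For $\xi_j>0$,
\[\partial_jG(\xi)=-\frac1{2\pi^2}\int_{\eta_j>0}\Big(\frac1{|\xi-\eta|^2}-\frac1{|\xi-\eta^*|^2}\Big)\partial_jS(\eta)\,d\eta>0.\]
This function is superharmonic in $\{\xi_j>0\}$, and Hopf's lemma gives $\partial_j^2G(0)>0$. Thus $G>0$ away from $0$, and $D^2G(0)$ is positive definite.

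Now approximate $\kappa$ in $L^2$ by uniformly bounded even densities $\kappa_l\in C_c^\infty(-1,1)$, with the same integral, which vanish near $0$. The map $\zeta\mapsto\log|\zeta-i\,\cdot\,|\in L^2(-1,1)$ is of class $C^{1/2}$, so $S_l\to S$ in $C^{1/2}_{loc}$. By dominated convergence and Schauder estimates, $G_l\to G$ in $C^2_{loc}$. Since $G_l(0)=0$, $\nabla G_l(0)=0$ and \eqref{Ginf} is uniform, ii) holds for $\kappa_l$ when $l$ is large.
\end{proof}

For small $\rho>0$ we set
\[\Om_\mu^\rho=\Om_\mu\cap(\rho D\times\R).\]
We parametrize $\rho D$ by $\zeta\mapsto\rho\Psi(\zeta/\rho^\nu)$ and let $v=u/\operatorname{Re}\zeta$. As $\rho\to0$, the denominator tends to $r^\nu\cos\nu\theta$. So by (H2), near the points $(0,0,z_i)$, the function $v$ and its $z$-derivatives converge uniformly to the corresponding functions for $\Om_\mu$.

Fix a closed segment centered at $\Psi(0)$ inside the flat part of $\partial D$, and let $J\subset\partial(\rho D)$ be its dilation by $\rho$. Consider the box of parameters
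\[\mathcal B=\{(\mu,\sigma)\in\R^g\times\R^g:\ |\mu_i|\le s^{3/2},\ |\sigma_i-z_i|\le s\}.\]

\begin{lemma}\label{l:round}
There are disjoint cylinders $Z_i=\{r\le r_0,\ |z-z_i|\le\ell\}$, $i\le g$, with the following property. If $s$, and then $\rho$, are small enough, then for all $(\mu,\sigma)\in\mathcal B$ the domain $\Om^\rho_\mu$ satisfies:
\begin{itemize}
\item[i)] $v_{zz}>0$ in $Z_i$, and $v>0$ on the bases of $Z_i$.
\item[ii)] On $J\times\{\sigma_i\}$, $v$ has the sign of $\mu_i$ if $|\mu_i|=s^{3/2}$, and $v_z$ has the sign of $\sigma_i-z_i$ if $|\sigma_i-z_i|=s$.
\item[iii)] Outside the cylinders, $N$ is regular and is homeomorphic to the corresponding set in Theorem \ref{t:holes}, in the sense of Lemma \ref{l:stab}. On the faces $\theta=\pm\pi/5$, $f$ has exactly one zero with $z=\sigma_i$ and $r\ge r_0$, and $\partial_rf\ne0$ there.
\item[iv)] On $\overline{\rho D}\cap\{r\le r_0\}$, the function $v(\cdot,\sigma_i)$ has a unique maximum point. This point is interior to $J$, and it is a nondegenerate critical point in the variables $(x,y)$.
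\end{itemize}
\end{lemma}

\begin{proof}
For $\rho=0$ and $\mu=0$ the trace $A_1=F\sin z$ has a nondegenerate zero minimum at $z_i$. Choose $\ell$ so that $A_1''>0$ and $TA_1>0$ for $|z-z_i|\le\ell$. For small $r_0$ we then have i), and $v(\cdot,z_i)<0$ for $0<r\le r_0$. So $N\cap Z_i$ consists of two graphs over the cross-section, which touch only on the axis.

Assertions i) and iii) now follow from (H2), Lemma \ref{l:stab} and Theorem \ref{t:holes}. For $\rho=0$ and $(\mu,\sigma)\in\mathcal B$ we have
\[A_1(\sigma_i)=\mu_i\sin\sigma_i+O(s^2),\qquad A_1'(\sigma_i)=(\sigma_i-z_i)F''(z_i)\sin z_i+O(s^{3/2}).\]
This gives ii) for small $\rho$.

We turn to iv), and regard $v$ as a function of $(\xi,z)$. Let
\[S_\rho=\rho^{2-2\nu}S(\xi/\rho^\nu),\qquad G_\rho=\rho^2G(\xi/\rho^\nu).\]
By \eqref{R4}, $\Delta_\xi v=-S_\rho Tv$ in a ball of $\R^4$ independent of $\rho$. The equation holds across the line $\xi'=0$, because $v$ is bounded. Put $a=\frac12Tv(0,\sigma_i)$, which is bounded away from zero, and
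\[E(\xi)=v(\xi,\sigma_i)-v(0,\sigma_i)+aG_\rho(\xi).\]
By (H2), $Tv$ is uniformly H\"older continuous in the original variables, with an exponent $\gamma$ which we may take less than $\frac12$. Let $\vartheta=(2+\gamma)/\nu<1$. Then $E$ is bounded and
\[|\Delta E|\le C(|\xi|+\rho^\nu)^{\vartheta-2}.\]
The Newtonian potential of $\Delta E$ on the ball is bounded, and its gradient is at most $C(|\xi|+\rho^\nu)^{\vartheta-1}$. The remaining part of $E$ is a bounded harmonic function. Since $E(0)=0$, in a smaller fixed ball we get
\begin{equation}\label{E}
|E(\xi)|\le C(|\xi|+\rho^\nu)^{\vartheta},
\end{equation}
with $C$ independent of $r_0$, $\rho$, $\mu$ and $\sigma$.

For $|\xi|\ge\rho^\nu$ we have $G_\rho\ge c|\xi|^{2/\nu}$, and $\vartheta>2/\nu$. So if $r_0$ was chosen small enough, $v(\xi,\sigma_i)<v(0,\sigma_i)$ at all such points of the cross-section. On the other hand, \eqref{E} and Schauder estimates give
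\[\rho^{-2}\big(v(\rho^\nu\xi,\sigma_i)-v(0,\sigma_i)\big)=-aG(\xi)+O(\rho^\gamma)\qquad\text{in }C^2(\{|\xi|\le1\}).\]
By Lemma \ref{l:D} the maximum point is unique and nondegenerate, and it satisfies $|\xi|=o(\rho^\nu)$. Invariance under rotations of $\xi'$ forces $\xi'=0$. So the point is interior to $J$.
\end{proof}

Fix $s$ and $\rho$. The last modification is a slight fold at each height $\sigma_i$. For $\delta\ge0$ and $(\mu,\sigma)\in\mathcal B$ we define the convex domain
\[\Om^{\rho,\delta}_{\mu,\sigma}=\Om_\mu\cap\Big\{x>\rho\,h(y/\rho)+\delta\sum_{i=1}^g|z-\sigma_i|\Big\}.\]

\begin{lemma}\label{l:handles}
There are arbitrarily small $\delta>0$, and $(\mu,\sigma)\in\mathcal B$, for which the nodal set of $\Om^{\rho,\delta}_{\mu,\sigma}$ is a connected surface with $b$ boundary curves and Euler characteristic $2-2g-b$. All its points are regular, and only finitely many of them are nonsmooth boundary points.
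\end{lemma}

\begin{proof}
Near $J\times\{\sigma_i\}$ the domain is a wedge whose edge is parallel to the $y$-axis. Its opening is $\pi/\nu'$, where
\[\nu'=1+\frac{2\delta}\pi+O(\delta^2).\]
In this proof $r,\theta,X,Y$ refer to this wedge, and $y$ is the variable along its edge. We set $\hat v=u/Y$ and let $A_k^i(y)$, $y\in J$, be the coefficients given by Lemma \ref{l:edge}. They depend continuously on $(\delta,\mu,\sigma)$ with all their derivatives, up to $\delta=0$.

For $\delta=0$ we have $Y=x-\rho h(0)$ and $X=z-\sigma_i$. Moreover $\hat v=\omega v$, where $\omega=\omega(x,y)$ is smooth and positive. Hence
\begin{equation}\label{A0}
A_1^i=\omega v,\qquad A_2^i=\omega v_z\qquad\text{on }J\times\{\sigma_i\},\quad\text{if }\delta=0.
\end{equation}

\noindent{\bf Step 1: choice of the parameters.}
Let $\tau=e^{-1/\delta^2}$ and $\Theta_i=\tau+\max_JA_1^i$. We claim that for small $\delta$, at each point of the closed set $\{\Theta_i=0\}\subset\mathcal B$, the maximum point $y_i$ of $A_1^i$ is unique, interior and nondegenerate. Indeed, at any limit of such parameters as $\delta\to0$ we have $\max_J\omega v(\cdot,\sigma_i)=0$. The claim then follows from Lemma \ref{l:round} iv) and $C^2$ convergence.

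So $y_i$ is continuous on $\{\Theta_i=0\}$, and we extend it to a continuous map $\mathcal B\to J$. By \eqref{A0} and Lemma \ref{l:round} ii), for small $\delta$ the function $\Theta_i$ has opposite signs on the faces $\mu_i=\pm s^{3/2}$ of $\mathcal B$. Likewise $A_2^i(y_i)$ has opposite signs on the faces $\sigma_i=z_i\pm s$. The Poincar\'e--Miranda theorem gives $(\mu,\sigma)\in\mathcal B$, depending on $\delta$, such that
\begin{equation}\label{tune}
A_1^i(y_i)=\max_JA^i_1=-\tau,\qquad A_2^i(y_i)=0\qquad(i\le g).
\end{equation}
We let $\delta\to0$ along a sequence on which $(\mu,\sigma,y_i)\to(\mu^*,\sigma^*,y_i^*)$.
\medskip

\noindent{\bf Step 2: the limit nodal set.}
Let $N^*$ be the nodal set of $\Om^\rho_{\mu^*}$, and let $p_i=(\rho h(0),y_i^*,\sigma_i^*)$. By \eqref{A0} and \eqref{tune},
\[v(p_i)=v_z(p_i)=0.\]
By Lemma \ref{l:round} iv), $v(\cdot,\sigma_i^*)<0$ on the rest of the cross-section of $Z_i$. By part i) of the same lemma, $v$ has exactly two zeros, both simple, on every other vertical segment of $Z_i\cap\overline{\Om^\rho_{\mu^*}}$. So $N^*\cap Z_i$ again consists of two disks which touch at one boundary point.

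With part iii), we see that $N^*$ is regular away from the $p_i$, and that separating its two sheets at each $p_i$ gives the surface $\widehat N$ of Theorem \ref{t:holes}. Apart from $p_i$, the set $N^*$ meets the limit position of the $i$-th fold at just one point. This point lies on a flat face. The fold is straight there, and the derivative of $f$ along it is not zero.
\medskip

\noindent{\bf Step 3: reduction to a planar problem near $p_i$.}
We drop the index $i$. In the limit $\hat v(p)=0$, $\nabla\hat v(p)=0$, $\hat v_{xx}(p)<0$ and $\hat v_{yy}(p)<0$. Choose a cylinder
\[Z'=\{r\le r_2,\ |y-y^*|\le\ell_2\},\]
with $\ell_2$ and then $r_2$ small and independent of $\delta$. For small $\delta$ we have $\hat v_{yy}\le-c<0$ in $Z'$. On the two bases $\hat v$ is negative, and $\hat v_y$ has opposite signs.

Let $M(r,\theta)=\max_y\hat v$. Then $N\cap Z'$ consists of two copies of $\{M\ge0\}$, glued along $\{M=0\}$. By \eqref{exp} and \eqref{tune}, the maximum is attained at a point which differs from the maximum point of $A_1$ by $-A_2'X/A_1''+O_*(r^2)$. Therefore
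\begin{equation}\label{M}
M=-\tau+\alpha r^2+r^{2\nu'}\Phi(\theta)+O_*(r^3),\qquad\Phi=\beta\sin^2\nu'\theta-A_3\cos^2\nu'\theta,
\end{equation}
uniformly in $\delta$, where
\[\alpha=-\frac{A_1''+\lambda_2A_1}{4(\nu'+1)},\qquad\beta=3A_3+\frac{(A_2')^2}{2|A_1''|}.\]
All the coefficients are evaluated at the maximum point of $A_1$. In the limit $\delta=0$,
\[8\alpha=-\hat v_{yy}(p)>0,\qquad 2(\alpha-A_3)=\hat v_{xx}(p)<0.\]
Hence $0<\alpha<A_3<\beta$ for small $\delta$, with gaps bounded away from zero.

For $\delta=0$, formula \eqref{M} holds with $\tau=0$ and $\nu'=1$. It shows that $\{M\ge0\}$ consists of two curvilinear sectors, one next to each face. Their doubles are the two disks which form $N^*\cap Z'$. They and their traces on the boundary are transversal to $\{r=r_2\}$.
\medskip

\noindent{\bf Step 4: the set $\{M\ge0\}$ for $\delta>0$.}
Put $t=r^{2\nu'-2}$, and let $r_-$ be the radius at which $t=\alpha/(2A_3)$. Then $r_-\to0$ and $r_-\ge e^{-C/\delta}$, so $\tau\le r_-^3$ for small $\delta$.

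For $0<r\le r_-$ we have
\[\partial_rM\ge r\big((2-\nu')\alpha-Cr\big)>0.\]
Moreover $M=-\tau<0$ at $r=0$, and $M>0$ at $r=r_-$. So in this region $\{M=0\}$ is a single regular arc $\gamma_1$, which joins the two faces.

For $r_-\le r\le r_2$ the term $\tau$ can be absorbed in the remainder, and
\[r^{-2}M=\alpha+t\,\Phi(\theta)+O_*(r),\qquad\frac\alpha{2A_3}\le t\le1.\]
This is positive where $\Phi\ge0$, in particular near the faces. On the interval $\{\Phi\le0\}$, the function $\Phi$ has a single critical point, which is a nondegenerate minimum. If $r_2$ is small, the same is true of $r^{-2}M(r,\cdot)$. Its minimum value is
\[e(r)=\alpha-A_3t+O(r).\]
We have $e(r_-)>0$. Also $e(r_2)<0$ for small $\delta$, because $r_2^{2\nu'-2}\to1$.

At any zero of $e$ we must have $t\le\frac12(1+\alpha/A_3)$, and hence $r\le e^{-c/\delta}$. At such a zero,
\[re'(r)=-(2\nu'-2)\alpha+O(r)<0.\]
So $e$ has exactly one zero, and this zero is simple. Thus in the second region $\{M=0\}$ is a single regular arc $\gamma_2$. It avoids the faces and has both ends on $\{r=r_2\}$.

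We conclude that $\{M\ge0\}$ is a closed disk which does not contain $r=0$. In cyclic order, its boundary consists of $\gamma_1$, a segment of one face, an arc of $\{r=r_2\}$, $\gamma_2$, a second arc of $\{r=r_2\}$, and a segment of the other face.
\medskip

\noindent{\bf Step 5: conclusion.}
The double of this disk along $\gamma_1\cup\gamma_2$ is an annulus. Each of its two boundary circles consists of one arc on the side of $Z'$ and one arc on the boundary of the domain. All its points are regular. Indeed $\hat v_y\ne0$ at the zeros lying over $\{M>0\}$, while $\nabla M\ne0$ on $\gamma_1\cup\gamma_2$ and $\partial_rM\ne0$ at the ends of $\gamma_1$.

Outside the cylinders $Z_i'$ we apply Lemma \ref{l:stab}. The exceptional points are the two points in Theorem \ref{t:holes} i), slightly displaced, and the $g$ points found in Step 2. Near each of them all the domains are invariant in the horizontal direction of the face on which the point lies.

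Hence $N$ is obtained from $\widehat N$ by replacing $g$ pairs of disks with $g$ annuli, attached along the same arcs. The arcs on the boundary of the domain join the same pairs of endpoints as before. So $N$ is connected and has $b$ boundary curves, and
\[\chi(N)=\chi(\widehat N)-2g=2-b-2g.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Take the domain of Lemma \ref{l:handles} if $g\ge1$, and that of Theorem \ref{t:holes} if $g=0$. Its signed distance function $d$, taken negative inside, is convex. Let $d_j$ be mollifications of $d$ with kernels of shrinking compact support.

The domains $\{d_j<0\}$ are smooth and convex. They converge in $C^\infty$ near the smooth boundary points, and they inherit every local translation invariance. By Lemma \ref{l:stab} with $Z=\emptyset$, for large $j$ their nodal sets are regular and have the same topology.

Fix such a $j$. For small $t>0$ the domain
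\[\Om=\{p:\ d_j(p)+t|p|^2<0\}\]
satisfies $(P0)$, and Lemma \ref{l:stab} applies once more. So $N$ is a smooth connected surface, transversal to $\partial\Om$, with $b$ boundary curves and Euler characteristic $2-2g-b$. It is orientable because it is a regular level set. This gives $(P1)$ and $(P2)$.

Every modification made after Theorem \ref{t:holes} can be taken arbitrarily small, so the $b-1$ nondegenerate saddle points persist. Together with a maximum point and a minimum point they give $(P3)$. Finally $\Om$ is as close as we wish to $\Om_0$, and $\Om_0$ is as close as we wish to $\Pi$.
\end{proof}

\section{Higher dimensions}
In this section $z\in\R^{n-2}$ and $T=\Delta_z+\lambda$. Lemma \ref{l:edge} holds with the same proof, in which $z$ enters only through the bounds on the $z$-derivatives.

Let $K\subset\R^n$ be smooth, convex, invariant under rotations of $(x,y)$, and close to $\{r<4\}\times(0,\pi)^{n-2}$. As before, $\Om_0=K\cap(W_\nu\times\R^{n-2})$ is admissible and satisfies \eqref{base}. Let $z_0$ be the center of the cube, and let $I=\{|z-z_0|\le\frac12\}$. For $\Om_0$ we have $A_1=0$ and $A_2>0$ on $I$.

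\begin{lemma}\label{l:Fn}
Let $z_1,\dots,z_m$ be distinct interior points of $I$. There is a smooth function $P$, with nondegenerate zero minima at the $z_i$, for which the following holds. There are admissible deformations $\Om_{\e,t}$ of $\Om_0$, defined for small $(\e,t)\in\R^2$, such that
\[A_1(z_i)=t,\qquad\nabla A_1(z_i)=0,\qquad A_1=\e P+O(\e^2+|t|)\ \text{ in }C^2(I).\]
\end{lemma}

\begin{proof}
Repeat the duality argument of Lemma \ref{l:F}, with $\{r<1\}$ replaced by $\{r<1,\ |z-z_0|<1\}$. The closure of this set lies in $K$, and its complement in $\Om_0$ is connected. In place of $U^j$ use the separated solutions $c(r)\,Y\cos(k\cdot z+k_0)$ with $c(0)=1$.

It follows that the closure of the range of $V\mapsto\dot A_1[V]$ in $C^2(I)$ contains all trigonometric polynomials, and therefore all smooth functions. We approximate $\prod_i|z-z_i|^2$ and correct the values and gradients at the $z_i$. The implicit function theorem concludes the proof as before.
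\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
On the face $\theta=\pi/5$ the sign of $f$ is that of
\[w^+=A_1-\tfrac1{14}r^2\,TA_1+A_2r^{5/2}+O(r^4).\]
In this face consider the disjoint cells $Q_i=\{0\le r\le r_1,\ |z-z_i|\le\ell\}$, where $\ell$ is so small that $D^2P>0$ on each of them. Choose $r_1$ so that the last two terms of $w^+$ add up to at least $cr^{5/2}$ on $Q_i$, and so that $P-\frac1{14}r^2\,TP>0$ where $|z-z_i|=\ell$.

Fix a small $\e>0$ and take first $t=0$. Then $w^+>0$ on the parts $r=r_1$ and $|z-z_i|=\ell$ of $\partial Q_i$. Also $w^+(r,z_i)<0$ for small $r>0$, because $TA_1(z_i)>0$.

Now take $t>0$ small. Then $w^+>0$ on $Q_i\cap\{r=0\}$ as well. So $f$ is positive on $\partial Q_i$ and negative at some point of $Q_i$.

Finally approximate $\Om_{\e,t}$ by smooth convex domains with positive principal curvatures, and identify the boundaries by radial projection from an interior point. By (H1), $\lambda_2$ remains simple and the signs just found persist. Each of the $m$ cells therefore contains a point of $N$, while its boundary does not meet $N$. Hence $N\cap\partial\Om$ has at least $m$ components.
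\end{proof}

\end{document}
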